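\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\capa}{\operatorname{cap}}

\begin{document}

\title[Boundary blow-up solutions in rough domains]{Boundary blow-up solutions: uniqueness for monotone nonlinearities in rough domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be any continuous nondecreasing function satisfying the Keller--Osserman condition. We prove that $\Delta u=f(u)$ has exactly one boundary blow-up solution in every bounded domain satisfying the capacity density condition. This includes all bounded simply connected planar domains and, in every dimension, Lipschitz and NTA domains. The boundary need not be a graph near any point. In an arbitrary bounded domain, we show that a solution which blows up at least at the one-dimensional rate is the maximal solution. The main tool is an inequality of Li--Yau type for the torsion functions of the superlevel sets of a supersolution. It produces a positive supersolution of the linearized equation without any convexity of $f$ or of the domain.
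\end{abstract}
\maketitle

\section{Introduction}

Let $n\ge2$, and let $f:\R\to\R$ be continuous and nondecreasing. Suppose that a primitive $F$ of $f$ is eventually positive and satisfies the Keller--Osserman condition
\begin{equation}\label{KO}
\psi(t):=\int_t^\infty\frac{ds}{\sqrt{2F(s)}}<\infty\qquad\text{for large }t.
\end{equation}
Nothing else will be required of $f$. In particular, it may be constant on arbitrarily long intervals.

For a bounded domain $\Omega\subset\R^n$ we consider the problem
\begin{equation}\label{BVP}
\begin{aligned}
\Delta u&=f(u)&&\text{in }\Omega,\\
u(x)&\to\infty&&\text{as }d(x):=\dist(x,\partial\Omega)\to0,
\end{aligned}
\end{equation}
whose solutions are known as \emph{boundary blow-up solutions} or \emph{large solutions}. We take solutions to be continuous and read the equation in the sense of distributions. They are classical if $f$ is locally H\"older continuous.

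Existence in regular domains goes back to Keller \cite{K} and Osserman \cite{O}. Uniqueness has been proved under many different extra hypotheses on $f$; see \cite{BM,LM,MV1,MV2,DKS,LGMV}. The basic question is whether monotonicity alone is enough. Costin and Dupaigne \cite{CD} showed that it is enough in a ball. Costin, Dupaigne, and Goubet \cite{CDG} raised the question for smooth domains, and Kim \cite{Kim} records it as open even for ellipsoids. Some restriction on $\Omega$ is unavoidable: for $f(t)=t_+^p$ with $p>1$ close to $1$, a punctured ball carries infinitely many large solutions \cite{CDG}.

Our starting point is the paper of Kim \cite{Kim}. He proves that a large solution $u$ in an arbitrary bounded domain is unique if
\[
Q_u:=\frac{|\nabla u|^2}{2F(u)}
\]
has upper limit at most $1$ at the boundary, provided that $F^{-\alpha/2}$ is integrable at infinity and $F^{-\alpha/2}f$ is eventually nondecreasing for some $\alpha\in(0,1)$. He deduces uniqueness in $C^{1,1}$ domains under a further growth condition. He also obtains it in convex domains when $\sqrt F$ is eventually convex.

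We show that monotonicity is enough, and that smoothness of the boundary plays no role. Recall that $\Omega$ satisfies the \emph{capacity density condition} if, for some $c_0,r_0>0$,
\begin{equation}\label{CDC}
\capa\bigl(\overline B_r(z)\setminus\Omega,\,B_{2r}(z)\bigr)\ge c_0r^{n-2}
\qquad(z\in\partial\Omega,\ 0<r\le r_0),
\end{equation}
where $\capa$ is the variational $2$-capacity; see \cite{An,HKM}. Theorem~\ref{thm:cdc} states that \emph{under \eqref{KO} and \eqref{CDC}, problem \eqref{BVP} has exactly one solution}. Condition \eqref{CDC} is known to hold for
\begin{itemize}
\item every bounded simply connected domain in the plane;
\item every domain with $|B_r(z)\setminus\Omega|\ge cr^n$ for $z\in\partial\Omega$ and small $r$, and so for convex, Lipschitz, and NTA domains;
\item every domain whose boundary is Ahlfors regular of dimension greater than $n-2$.
\end{itemize}
Slits, spirals, and snowflakes are therefore allowed.

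Following the plan of \cite{Kim}, we derive this from a criterion that is valid in every bounded domain. Theorem~\ref{thm:crit} states that a supersolution $v$ which blows up on $\partial\Omega$ and satisfies
\begin{equation}\label{rate}
\limsup_{d(x)\to0}\frac{\psi(\beta v(x))}{d(x)}<\infty\qquad\text{for every }\beta>1
\end{equation}
lies above every subsolution. Since $\psi^{-1}$ is the one-dimensional blow-up profile, \eqref{rate} is a crude lower bound on the rate of blow-up. For a large solution it follows from mere boundedness of $Q_u$. Under \eqref{CDC} it holds automatically. It is also automatic when $\psi$ is slowly varying and $\partial\Omega=\partial\overline\Omega$; see Corollary~\ref{cor:slow}.

Let us describe the main idea. To compare two large solutions, one wants to enlarge one of them slightly while keeping it a supersolution. Infinitesimally, this asks for a positive supersolution of the operator $\Delta-f'(v)$. If $f$ is convex and $f(0)=0$, then $v$ itself will do. If the boundary is a graph, then translations are available locally. We have neither. Our substitute is, up to a regularization and an additive constant,
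\begin{equation}\label{Yintro}
Y(x)=\frac{n-1}{n+1}\,v(x)+\int\tau[v>\sigma](x)\,df(\sigma),
\end{equation}
where $\tau[v>\sigma]$ is the torsion function of the set $\{v>\sigma\}$. Theorem~\ref{thm:key} shows that
\[
\Delta Y\le f'(v)Y-\frac2{n+1}f(v)
\]
up to an arbitrarily small error, for every nondecreasing $f$ and whatever the shape of the level sets. Moving $v$ with velocity $Y$ raises it rapidly near the boundary at a controlled cost in the interior.

Several ingredients are borrowed. The proof of Theorem~\ref{thm:key} combines Weinberger's $P$-function \cite{W} with a quotient modeled on the Li--Yau inequality \cite{LY}. It avoids critical levels by adding a variable, a device familiar from level set flows \cite{ES}. The resulting bound for a product of gradients is reminiscent of the Alt--Caffarelli--Friedman formula \cite{ACF}. We use Julin's Harnack inequality \cite{J}, and our last step, which reduces a gap by a fixed amount at many scales, is in the spirit of the iteration in \cite{DKS}.

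Theorem~\ref{thm:cdc} contains the uniqueness theorems of \cite{CD,CDG} in dimensions $n\ge2$, those of \cite{Kim} for $C^{1,1}$ and convex domains, and the autonomous case of the theorem of L\'opez-G\'omez, Maire, and V\'eron \cite{LGMV} for Lipschitz domains. In an arbitrary domain, Theorem~\ref{thm:crit} assumes much less than the criterion of \cite{Kim}, but it yields maximality rather than uniqueness. For convex or power-like $f$, the results of \cite{MV2,MV3,LGMV} reach some domains that violate \eqref{CDC}. We do not decide whether uniqueness holds for every $f$ in every Wiener regular domain.

Section~\ref{sec2} contains the barriers that we need. The supersolution \eqref{Yintro} is constructed in Section~\ref{sec3} and is used in Section~\ref{sec4} to deform supersolutions. The criterion is proved in Section~\ref{sec5} and applied in Section~\ref{sec6}. Theorems~\ref{thm:key}, \ref{thm:crit}, and \ref{thm:cdc} carry the main content of the paper.

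\section{Preliminaries}\label{sec2}

A \emph{supersolution} is a continuous function with $\Delta v\le f(v)$ in the sense of distributions, and a \emph{subsolution} satisfies the opposite inequality. A supersolution in $\Omega$ is \emph{large} if it tends to $\infty$ at $\partial\Omega$. We extend large supersolutions by $+\infty$ outside $\Omega$.

Two standard facts will be used freely. First, the minimum of two supersolutions is a supersolution, by Kato's inequality. Second, if $u$ is a subsolution and $v$ a supersolution in a bounded open set $O$, with $\limsup(u-v)\le0$ at $\partial O$, then $u\le v$ in $O$. Indeed, $u-v$ is subharmonic where it is positive.

We say that $f$ is \emph{normalized} if, in addition to the standing assumptions, $f\in C^\infty(\R)$, $f=0$ on $(-\infty,0]$, and $F(0)=0$.

\begin{lemma}[Normalization]\label{lem:norm}
Let $v$ be a large supersolution, $t_0=\min v$, and $\eta>0$. There is a normalized $\tilde f$ for which $v-t_0+\eta$ is a large supersolution, and for which $(u-t_0)_+$ is a subsolution whenever $u$ is a subsolution for $f$. Moreover, as $t\to\infty$,
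\[
(1-o(1))\,\psi(t+t_0)\le\tilde\psi(t)\le(1+o(1))\,\psi(t+t_0-\eta).
\]
\end{lemma}

\begin{proof}
We have $f(t_0)\ge0$, since otherwise $v$ would be strictly superharmonic near a minimum point. Put $f_1(t)=f(t+t_0)$ for $t\ge0$ and $f_1(t)=0$ for $t<0$. Let $\tilde f$ be the convolution of $f_1$ with a smooth probability density supported in $[0,\eta]$. Then $f_1(t-\eta)\le\tilde f(t)\le f_1(t)$. All the assertions follow from this and Kato's inequality.
\end{proof}

Condition \eqref{rate} passes to the normalized problem, because $\beta>1$ is arbitrary. So does the condition $\psi(2t)/\psi(t)\to1$. As $\eta$ is arbitrary, it is enough to treat normalized $f$ when proving that a large supersolution dominates all subsolutions. \emph{From now on $f$ is normalized, except where we say otherwise.}

Large supersolutions are then nonnegative, and $F(t)\le tf(t)$ for $t\ge0$. Set $\psi=\infty$ where $f=0$. On $\{f>0\}$ the function $\psi$ is a decreasing bijection onto $(0,\infty)$, and $\phi:=\psi^{-1}$ satisfies $\phi'=-\sqrt{2F(\phi)}$ and $\phi''=f(\phi)$. Also
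\begin{equation}\label{elem}
\frac{t-s}{\sqrt{2F(t)}}\le\psi(s)-\psi(t)\le\frac{t-s}{\sqrt{2F(s)}}\qquad(s<t,\ f(s)>0).
\end{equation}
The exhaustion procedure of Loewner and Nirenberg \cite{LN} gives the \emph{maximal solution} in $\Omega$. It is smooth and nonnegative and lies above every subsolution, though it need not be large.

The next lemma is Keller's estimate \cite{K} in the form that we need.

\begin{lemma}[Upper bound]\label{lem:keller}
For each $\beta>1$ there is $C_\beta$ such that every subsolution $u$ in $\Omega$ satisfies $d\le C_\beta\,\psi(u/\beta)$.
\end{lemma}

\begin{proof}
We may assume $f(u(x))>0$. Let $a<u(x)$ with $f(a)>0$, and let $V$ be the radial solution with $V(0)=a$ and $V'(0)=0$. It is increasing, so $V'/r\le f(V)/n$ and $V''\ge f(V)/n$. By the convexity of $F$,
\[
(V')^2\ge\tfrac2n\bigl(F(V)-F(a)\bigr)\ge\tfrac2n\,(1-a/V)\,F(V).
\]
Hence $V$ blows up at a radius not exceeding
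\[
\sqrt n\int_a^\infty\Bigl(\frac t{t-a}\Bigr)^{1/2}\frac{dt}{\sqrt{2F(t)}}
\le C\Bigl(\frac a{\sqrt{F(a)}}+\psi(a)\Bigr)\le C_\beta\,\psi(a/\beta).
\]
By comparison, $d(x)$ cannot exceed this radius. Let $a\uparrow u(x)$.
\end{proof}

We shall also use explicit barriers on the cubes
\[
\cC(y,r):=\Bigl\{x:\max_i|x_i-y_i|<\frac r{2\sqrt n}\Bigr\}\subset B_{r/2}(y).
\]
Set $U_{y,r}=\infty$ outside $\cC(y,r)$, and inside it put
\[
U_{y,r}(x):=2\sum_{i=1}^n\sum_\pm\phi\Bigl(\frac r{6n}\pm\frac{x_i-y_i}{3\sqrt n}\Bigr).
\]
Then $\Delta U_{y,r}\le\frac49f(U_{y,r}/2)$. Thus $U_{y,r}$ is a supersolution for $\frac12f$, and $\frac12U_{y,r}$ is a supersolution for $f$. If $u$ is a subsolution near the closed cube, we obtain
\begin{equation}\label{cube}
\begin{aligned}
U_{y,r}&\ge\max\{2u,\ \phi(r/2)\}&&\text{in }\cC(y,r),\\
U_{y,r}&\le4n\,\phi\bigl(r/(12n)\bigr)&&\text{in }\cC(y,r/2).
\end{aligned}
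\end{equation}

\begin{lemma}[Lower bound]\label{lem:spread}
Let $s,\rho,\lambda>0$ and
\[
L(\sigma):=\rho+\int_\sigma^s\frac{dt}{\sqrt{2F(t)+\lambda^2}+(n-1)t/\rho}\qquad(0\le\sigma\le s).
\]
Let $v\ge0$ be a supersolution near $\overline B_{L(0)}(z)$ with $v\ge s$ on $\overline B_\rho(z)$. Then $v\ge\sigma$ on $\overline B_{L(\sigma)}(z)$.
\end{lemma}

\begin{proof}
Let $\Psi(t)$ be the denominator and $V=L^{-1}$. Then $V'=-\Psi(V)$, and for $r\ge\rho$,
\[
V''+\frac{n-1}rV'\ge\Psi(V)\Bigl(\Psi'(V)-\frac{n-1}\rho\Bigr)\ge f(V).
\]
Compare $v$ with $V(|x-z|)$ in the annulus $\rho<|x-z|<L(0)$.
\end{proof}

The following is the main theorem of Julin \cite{J}, specialized to the Laplacian and rescaled.

\begin{theorem}\label{thm:julin}
There is $C_H=C_H(n)$, independent of $f$, such that every solution $u\ge0$ of $\Delta u=f(u)$ near $\overline B_{2\rho}(x)$ satisfies
\[
\int_{\inf_{B_\rho(x)}u}^{\sup_{B_\rho(x)}u}\frac{dt}{t+\rho\sqrt{F(t)}}\le C_H.
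\]
\end{theorem}

Finally, the \emph{torsion function} $\tau[O]$ of a smooth bounded open set $O$ solves $-\Delta\tau=1$ in $O$ and vanishes elsewhere. For a general bounded open set, $\tau[O]$ is the supremum of $\tau[O']$ over smooth $O'\Subset O$. It increases with $O$, and $\tau[B_\rho(z)]=(\rho^2-|x-z|^2)_+/(2n)$.

\begin{lemma}\label{lem:holes}
If every point of $O$ is within distance $Nr$ of the center of a ball of radius $r$ disjoint from $O$, then $\tau[O]\le C(n,N)\,r^2$.
\end{lemma}

\begin{proof}
Let $O'\Subset O$ be smooth, and let $\tau[O']$ attain its maximum $m$ at $x_1$. The function $\tau[O']+|x-x_1|^2/(2n)$ is subharmonic in $\R^n$. Averaging it over $B_{(N+1)r}(x_1)$ gives $m\le(1-(N+1)^{-n})\,m+(N+1)^2r^2$.
\end{proof}

\section{A supersolution of the linearized equation}\label{sec3}

If all level sets of $v$ were smooth, the coarea formula would show that the integral in \eqref{Yintro} has Laplacian
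\[
f'(v)\,|\nabla v|\,|\nabla\tau|-f(v),
\]
where $\tau$ is the torsion function of the superlevel set whose boundary passes through the point in question. The task is therefore to bound the product $|\nabla v|\,|\nabla\tau|$ by $Y$. We do this for a regularized torsion function, for which critical levels cause no difficulty.

\begin{theorem}\label{thm:key}
Let $q(x)=b-a|x|^2$ with $a,b>0$. Let $v\in C^\infty(\R^n)$ be a supersolution such that $v=q$ where $q\le-1$, and $v>-1$ elsewhere. For every $\delta\in(0,1)$ there is a smooth function $Y$ on $\{v>-2\}$ such that
\begin{equation}\label{Yineq}
\Delta Y\le f'(v)\,Y-\frac2{n+1}f(v)+\delta
\end{equation}
and
\begin{equation}\label{Ybounds}
\begin{aligned}
\frac12\int_0^\infty\tau[v>\sigma+\delta]\,f'(\sigma)\,d\sigma
&\le Y-(b+5)-\frac{n-1}{n+1}\,v\\
&\le2\int_0^\infty\tau[v>\sigma-\delta]\,f'(\sigma)\,d\sigma.
\end{aligned}
\end{equation}
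\end{theorem}

\begin{proof}
Write $c=\frac{n-1}{n+1}$. The symbols $\nabla$ and $\Delta$ act on $x$ only. For small $\ep\in(0,1)$, let
\[
\cD:=\{(x,\sigma):-3<\sigma<v(x)\},\qquad\cL:=\Delta+\ep^2\partial_\sigma^2,
\]
and let $p$ solve
\[
\cL p=-1\quad\text{in }\cD,\qquad p=0\quad\text{on }\partial\cD.
\]
In $\cD$ we have $|x|<\ell:=\sqrt{(b+3)/a}$, so $0<p\le p^*:=\ell^2/(2n)$. Put
\[
g:=-p_\sigma,\qquad\cD':=\cD\cap\{\sigma>-2\}.
\]
The boundary of $\cD'$ consists of the graph $\Gamma=\{\sigma=v(x)>-2\}$ and the closed section $\Sigma=\overline\cD\cap\{\sigma=-2\}$. The function $p$ is smooth on $\overline{\cD'}$. In this proof $C$ and $C'$ may depend on $v$ and $f$, but not on $\ep$.

\smallskip
\emph{Step 1. Behavior on $\Sigma$.}
For $\sigma<-1$ the domain $\cD$ is a piece of a paraboloid. There the function $p_0=(q(x)-\sigma)/(2an)$ satisfies $\cL p_0=-1$ and vanishes on the lateral boundary. The maximum principle gives
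\[
|p-p_0|\le2p^*\cos\frac{x_1}\ell\cdot\frac{\cosh\bigl((\sigma+2)/(\ell\ep)\bigr)}{\cosh\bigl(1/(\ell\ep)\bigr)}\qquad(-3<\sigma<-1).
\]
In the variables $(x,\sigma/\ep)$, the difference $p-p_0$ is harmonic and the lateral boundary near $\Sigma$ is smooth uniformly in $\ep$. By gradient estimates, the first derivatives of $p-p_0$ on $\Sigma$ are exponentially small. Hence, uniformly on $\Sigma$ as $\ep\to0$,
\begin{equation}\label{bottom}
p\to p_0,\qquad\nabla p\to-\frac xn,\qquad g\to\frac1{2an}.
\end{equation}
Hopf's lemma gives $g>0$ on $\Gamma$. Since $\cL g=0$, we conclude that $g>0$ on $\overline{\cD'}$ for small $\ep$.

\smallskip
\emph{Step 2. A subharmonic quotient.}
Define
\[
P:=|\nabla p|^2+\ep^2g^2+\frac2{n+1}\,p,\qquad H:=\frac Pg.
\]
Let $D$ be the gradient in the variables $(x,\sigma/\ep)$, in which $\cL$ is the Laplacian of $\R^{n+1}$. With $A:=D^2p+I/(n+1)$ we have
\[
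P=|Dp|^2+\tfrac2{n+1}p,\qquad DP=2A\,Dp,\qquad\cL P=2|A|^2.
\]
Thus $|DP|^2\le2P\,\cL P$. Since $\cL g=0$,
\begin{equation}\label{Hsub}
\cL H=\frac{\cL P}g-\frac{2\,DP\cdot Dg}{g^2}+\frac{2P\,|Dg|^2}{g^3}
\ge\frac1g\Bigl(\cL P-\frac{|DP|^2}{2P}\Bigr)\ge0.
\end{equation}

\smallskip
\emph{Step 3. An identity on $\Gamma$.}
Differentiating $p(x,v(x))=0$ once and twice, we find on $\Gamma$
\[
\nabla p=g\nabla v,\qquad
\Delta p+2\nabla p_\sigma\cdot\nabla v+p_{\sigma\sigma}|\nabla v|^2-g\,\Delta v=0.
\]
Since $\Delta p=-1-\ep^2p_{\sigma\sigma}$, it follows that
\[
\partial_\sigma\Bigl(\frac{|\nabla p|^2}g+\ep^2g\Bigr)
=2\nabla v\cdot\nabla p_\sigma+\bigl(|\nabla v|^2-\ep^2\bigr)p_{\sigma\sigma}=1+g\,\Delta v .
\]
Also $\partial_\sigma(p/g)=-1$ on $\Gamma$. Therefore
\begin{equation}\label{Hbdry}
H=g\,(|\nabla v|^2+\ep^2),\qquad H_\sigma=c+g\,\Delta v\le c+f(\sigma)\,g\qquad\text{on }\Gamma.
\end{equation}

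\smallskip
\emph{Step 4. Comparison.}
On $\overline{\cD'}$ set
\[
Z(x,\sigma):=c\sigma+\int_{-2}^\sigma f(s)\,g(x,s)\,ds,
\]
so that $Z_\sigma=c+fg$. Use $\Delta g=-\ep^2g_{\sigma\sigma}$ and integrate by parts twice. Since $g>0$ and $\int g\,ds\le p^*$, we get
\[
\cL Z=\ep^2\Bigl(2f'g-\int_{-2}^\sigma f''g\,ds\Bigr)\le C\ep^2(g+1).
\]
To remove this error, let $\Xi:=-p^2-C'|x|^2$. For large $C'$,
\[
\cL\Xi=2p-2|Dp|^2-2nC'\le-\ep^2g^2-2\le-\ep(g+1),
\]
while $\Xi_\sigma=2pg=0$ on $\Gamma$. By \eqref{Hsub} and \eqref{Hbdry}, the function $H-Z-C\ep\,\Xi$ is $\cL$-subharmonic in $\cD'$, and its $\sigma$-derivative is nonpositive on $\Gamma$. The direction $\partial_\sigma$ points out of $\cD'$ and is transversal to $\Gamma$. By Hopf's lemma, the maximum of this function is attained on $\Sigma$. There $Z=-2c$, and by \eqref{bottom},
\[
H\to\frac2n\,a|x|^2+\frac2{n+1}\bigl(b+2-a|x|^2\bigr)\le b+2.
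\]
Since $\Xi$ is bounded independently of $\ep$, we conclude that for small $\ep$
\begin{equation}\label{LiYau}
H\le Z+b+5\qquad\text{on }\overline{\cD'}.
\end{equation}

\smallskip
\emph{Step 5. Conclusion.}
Define
\[
Y(x):=b+5+Z(x,v(x))=b+5+c\,v(x)+\int_{-2}^{v(x)}p(x,s)\,f'(s)\,ds.
\]
We differentiate using $p=0$ and $\nabla p=g\nabla v$ on $\Gamma$, substitute $\Delta p=-1+\ep^2g_\sigma$, and integrate by parts. This gives
\begin{align*}
\Delta Y&=c\,\Delta v+f'(v)\,g\,|\nabla v|^2+\int_{-2}^{v}\Delta p\,f'\,ds\\
&=c\,\Delta v-f(v)+f'(v)\,g\,(|\nabla v|^2+\ep^2)-\ep^2\int_{-2}^{v}g\,f''\,ds.
\end{align*}
By \eqref{Hbdry} and \eqref{LiYau}, the third term is at most $f'(v)Y$. The last term is $O(\ep^2)$. This proves \eqref{Yineq} for small $\ep$.

It remains to prove \eqref{Ybounds}. Extend $p$ by zero, assume $16\ep^2p^*\le\delta^2$, and fix $\sigma\ge0$. By Sard's theorem, $v$ has regular values $\sigma_+\in(\sigma+\frac\delta2,\sigma+\delta)$ and $\sigma_-\in(\sigma-\delta,\sigma-\frac\delta2)$. For $|s-\sigma|<\delta/2$, the maximum principle yields
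\[
\tfrac12\,\tau[v>\sigma_+](x)-\frac{4p^*}{\delta^2}(s-\sigma)^2\le p(x,s)\le2\,\tau[v>\sigma_-](x)+\frac{4p^*}{\delta^2}(s-\sigma)^2 .
\]
For the first inequality one compares over $\{v>\sigma_+\}$, and for the second in $\cD$. Take $s=\sigma$ and integrate against $f'(\sigma)$.
\end{proof}

\section{A deformation of supersolutions}\label{sec4}

We now move a supersolution with the velocity given by Theorem~\ref{thm:key}. Small discrete steps are all that we need.

Fix $R$ with $\overline\Omega\subset B_{R/2}$. We first construct a barrier at infinity. Choose finitely many $y\in\partial B_{2R}$ such that the cubes $\cC(y,R/2)$ cover $\partial B_{2R}$, and let $U^0$ be the minimum of the corresponding functions $U_{y,R}$. Fix $a>0$ so large that
\[
q(x):=a(9R^2-|x|^2)>U^0(x)\qquad\text{on }\partial B_{2R}.
\]
Put $W_0=U^0$ in $B_{2R}$ and $W_0=\min\{U^0,q\}$ elsewhere. Note that $W_0=\infty$ in $B_R$.

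For $\frac12\le\mu\le1$, let $\cS_\mu$ be the set of $w\in C(\R^n)$ such that
\[
\Delta w\le\mu f(w)\ \text{ in }\R^n,\qquad w\ge0\ \text{ in }B_{3R},\qquad w=q\ \text{ outside }B_{3R}.
\]
These classes increase with $\mu$, and $\min\{W_0,M\}\in\cS_{1/2}$ for every $M>0$. For $w\in\cS_1$ define, on $\overline B_{3R}$,
\[
T[w]:=1+w+\int_0^\infty\tau[w>\sigma]\,f'(\sigma)\,d\sigma .
\]
Since $\tau[w>\sigma]\le3R^2$ for $\sigma\ge0$, and this function vanishes where $w\le\sigma$,
\begin{equation}\label{Tcrude}
1\le T[w]\le1+w+3R^2f(w).
\end{equation}

\begin{proposition}\label{prop:flow}
There is $C_1=C_1(n,f,R)$ with the following property. Let $W\in\cS_{1/2}$ and $w_0\in\cS_1$ with $w_0\le W$. Let $\Theta>0$ and $\kappa:=\min\{\frac1{n+1},\frac1{2\Theta}\}$. For every sufficiently large integer $J$, with $h:=\Theta/J$, there are functions
\[
w_0\le w_1\le\dots\le w_J\le W,\qquad w_j\in\cS_{1-\kappa jh},
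\]
such that
\begin{equation}\label{speed}
\min\Bigl\{W,\ w_j+\frac h5\,T[w_j]\Bigr\}\le w_{j+1}\le w_j+C_1h\,T[w_j]\qquad\text{on }\overline B_{3R}.
\end{equation}
\end{proposition}

We call $(w_j)$ a \emph{deformation of $w_0$ with ceiling $W$ and duration $\Theta$}.

\begin{proof}
Suppose that $w=w_j$ has been constructed, and let $\mu=1-\kappa jh\in[\frac12,1]$. The implied constants below depend only on $n$, $f$, $R$, and $\max W$. In particular they do not depend on $j$.

Let $\varrho_\eta$ be a radial mollifier, and set
\[
v:=w*\varrho_\eta+\eta'(16R^2-|x|^2),\qquad
2n\eta':=\sup|f(w)*\varrho_\eta-f(w*\varrho_\eta)|.
\]
Then $\eta'\to0$ as $\eta\to0$, and $\Delta v\le\mu f(v)$ in $B_{4R}$. For $|x|>3R+\eta$, the function $v$ is a concave radial quadratic polynomial whose coefficients tend to those of $q$. For small $\eta$ we may therefore apply Theorem~\ref{thm:key} to $v$ and $\mu f$, with $\delta=h^2$. We may also assume $|v-w|\le h^2$ on $\{w\ge-3\}\cup\{v\ge-3\}$.

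Since $f'$ is locally Lipschitz, shifting the levels by $O(h^2)$ changes the integrals in \eqref{Ybounds} by $O(h^2)$. As $\frac{n-1}{n+1}\ge\frac13$ and $\mu\ge\frac12$, we obtain
\begin{equation}\label{YT}
\tfrac14T[w]-O(h^2)\le Y\le(9aR^2+6)\,T[w]+O(h^2)\qquad\text{on }\overline B_{3R}.
\end{equation}
In particular $Y=O(1)$ there. Put
\[
\bar w:=v+hY+h^{3/2}(16R^2-|x|^2).
\]
By \eqref{Yineq} and Taylor's formula, in $B_{3R}$ and for small $h$,
\begin{align*}
\Delta\bar w&\le\mu f(v)+h\mu f'(v)Y-\tfrac{2h}{n+1}\,\mu f(v)+h^3-2nh^{3/2}\\
&\le\bigl(1-\tfrac{2h}{n+1}\bigr)\mu f(v+hY)+O(h^2)-2nh^{3/2}\\
&\le(\mu-\kappa h)\,f(\bar w).
\end{align*}
By \eqref{YT} and $T[w]\ge1$, we have $\frac h5T[w]\le\bar w-w\le C_1hT[w]$ for small $h$, with $C_1=9aR^2+7$.

Define $w_{j+1}=\min\{\bar w,W\}$ in $B_{3R}$ and $w_{j+1}=q$ elsewhere. On $\partial B_{3R}$ we have $\bar w>w=W$, so $w_{j+1}=W$ near this sphere. Hence $w_{j+1}\in\cS_{\mu-\kappa h}$, and \eqref{speed} holds.
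\end{proof}

The next lemma says that a short deformation costs little at a given point, while it raises the function considerably on small balls where it is already large.

\begin{lemma}\label{lem:cost}
Let $C_2:=10n(n+2)$. If $J$ is large enough, the deformation has the following properties.
\begin{enumerate}
\item[(i)] If $x_0\in B_R$ and $w_0(x_0)\le A$, then $w_j(x_0)\le w_0(x_0)+C_Ajh$ as long as $C_Ajh\le1$. Here $C_A$ depends only on $A,n,f,R$.
\item[(ii)] Let $1\le s\le s'$, and suppose that $w_0\ge s$ and $W\ge s'$ on a ball $\overline B_\rho(z)\subset B_R$. If
\[
C_2\int_s^{s'}\frac{dt}{t+\rho\sqrt{F(t)}}\le\Theta,
\]
then $w_J\ge s'$ on this ball.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows by induction from \eqref{Tcrude} and \eqref{speed}.

For (ii), put $G(t)=t+\rho\sqrt{F(t)}$. We claim that if $w\in\cS_1$ and $w\ge t>0$ on $\overline B_\rho(z)$, then
\begin{equation}\label{Tlower}
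T[w]\ge\frac{G(t)}{n(n+2)}\qquad\text{on }\overline B_\rho(z).
\end{equation}
Apply Lemma~\ref{lem:spread} with $t$ in place of $s$ and with $\lambda=t/\rho$. Then $L(0)\le2\rho$, and $\overline B_{2\rho}(z)\subset B_{3R}$. For $0<\sigma<t$, the set $\{w>\sigma\}$ therefore contains the open ball with center $z$ and radius $\rho+(t-\sigma)/\Lambda$, where $\Lambda=\sqrt{2F(t)}+nt/\rho$. So $\tau[w>\sigma]\ge\rho(t-\sigma)/(n\Lambda)$ on $\overline B_\rho(z)$. Since $\int_0^t(t-\sigma)f'(\sigma)\,d\sigma=F(t)$, we get
\[
T[w]\ge t+\frac{X^2}{n(\sqrt2\,X+nt)},\qquad X:=\rho\sqrt{F(t)}.
\]
Considering $X\le t$ and $X>t$ separately gives \eqref{Tlower}.

Let $s_j$ be the minimum of $w_j$ on the ball, and suppose $s_J<s'$. By \eqref{speed} and \eqref{Tlower}, $s_{j+1}\ge s_j+2hG(s_j)/C_2$ for all $j<J$. The function $G$ is at least $1$ and uniformly continuous on $[1,\max W]$, uniformly in $\rho\le R$. Hence $\int_{s_j}^{s_{j+1}}dt/G>h/C_2$ if $h$ is small, independently of the ball. Summing over $j$ contradicts the hypothesis.
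\end{proof}

\section{A uniqueness criterion via the blow-up rate}\label{sec5}

In this section $\Omega$ is an arbitrary bounded domain, $u$ is the maximal solution, and $v$ is a large supersolution satisfying \eqref{rate}. Our aim is to prove $u\le v$. For $M>0$ we write
\[
v^M:=\min\{v,M,W_0\}\in\cS_1 .
\]
The argument depends on the value of
\[
\omega:=\limsup_{t\to\infty}\frac{\psi(t)}{\psi(2t)}\in[1,\infty].
\]
For $f(t)=t(\log t)^p$ with $p>2$, for $f(t)=t^p$ with $p>1$, and for $f(t)=e^t$, one has $\omega=1$, $1<\omega<\infty$, and $\omega=\infty$, respectively. In the two extreme cases a single short deformation suffices, and we treat them first.

\begin{theorem}[A special case]\label{thm:special}
If $\omega=1$ or $\omega=\infty$, then $u\le v$.
\end{theorem}

\begin{proof}
It is enough to find, for every $\ep>0$, numbers $r\in(0,\ep)$ and $1\le s\le s'$ such that
\begin{equation}\label{close}
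v\ge s\ \text{ on }\{d\le r\},\qquad u\le s'\ \text{ on }\{d=r\},\qquad
\int_s^{s'}\frac{dt}{t+r\sqrt{F(t)}}\le\ep.
\end{equation}
Indeed, deform $v^{s'}$ with ceiling $\min\{W_0,s'\}$ and duration $C_2\ep$. By Lemma~\ref{lem:cost}(ii), $w_J\ge s'$ on $\overline B_r(z)$ for every $z\in\partial\Omega$. Thus $w_J\ge u$ on $\{d=r\}$, and by comparison in $\{d>r\}$. For fixed $x_0\in\Omega$ and small $\ep$, Lemma~\ref{lem:cost}(i) gives $u(x_0)\le v(x_0)+C\ep$, with $C$ independent of $\ep$.

\smallskip
\emph{The case $\omega=\infty$.}
Fix $\beta>1$. Some power of $\beta$ exceeds $2$, so there are $t_k\to\infty$ with $\psi(t_k)/\psi(\beta t_k)\to\infty$. Let $r=\sqrt{\psi(t_k)\psi(\beta t_k)}$ with $k$ large. By \eqref{rate}, $\psi(\beta v)<\psi(t_k)$ on $\{d\le r\}$. By Lemma~\ref{lem:keller}, $\psi(u/\beta)>\psi(\beta t_k)$ on $\{d=r\}$. So we may take $s=t_k/\beta$ and $s'=\beta^2t_k$. The integral in \eqref{close} is then at most $3\log\beta$, which is as small as we wish.

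\smallskip
\emph{The case $\omega=1$.}
By \eqref{elem}, $t/\sqrt{8F(t)}\le\psi(t/2)-\psi(t)=o(\psi(t))$. That is,
\begin{equation}\label{gamma}
\gamma(t):=\frac{\psi(t)\sqrt{F(t)}}t\to\infty .
\end{equation}
Also, \eqref{rate} with $\beta=2$ gives $\psi(v)\le C_*d$ near $\partial\Omega$ for some $C_*$. Fix $\eta\in(0,1)$. We let $r\to0$ below.

Given $x$ with $d(x)=r$, put $\xi(y)=(1-\eta)\bigl(r-\sqrt{|y-x|^2+\eta^2r^2}\bigr)$ and $V=\phi(\xi)$ on the ball $\{\xi>0\}\Subset\Omega$. Then
\[
\Delta V\le(1-\eta)f(V)+\frac{n\sqrt{2F(V)}}{\eta r},\qquad
f(V)\ge\frac{F(V)}V\ge\frac{\gamma(V)\sqrt{F(V)}}r .
\]
Since $V\ge\phi(r)$, \eqref{gamma} shows that $V$ is a supersolution for small $r$. Hence $u\le s':=\phi((1-\eta)^2r)$ on $\{d=r\}$.

Next let $s_1=\phi(C_*\eta r)$ and $s=\phi((1+2C_*\eta)r)$. For $z\in\partial\Omega$ we have $v\ge s_1$ on $\overline B_{\eta r}(z)$. By \eqref{gamma}, $t/(\eta r)=o(\sqrt{F(t)})$ uniformly for $s\le t\le s_1$. Apply Lemma~\ref{lem:spread} to $\min\{v,s_1\}$ with $\rho=\eta r$ and $\lambda=1$. It shows that $v\ge s$ on a ball about $z$ of radius at least
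\[
(1-o(1))\bigl(\psi(s)-\psi(s_1)\bigr)=(1-o(1))(1+C_*\eta)\,r>r.
\]
The integral in \eqref{close} is at most $\sqrt2\,(\psi(s)-\psi(s'))/r\le3(C_*+1)\eta$, and $\eta$ is arbitrary.
\end{proof}

When $1<\omega<\infty$, the available bounds only allow us to lift $v$ above $u$ by a deformation of bounded duration. We shall shorten this duration step by step, using the fact that the deformed functions are strict supersolutions.

\begin{theorem}\label{thm:crit}
Let $f$ be any continuous nondecreasing function satisfying \eqref{KO}, and let $\Omega$ be any bounded domain. A large supersolution satisfying \eqref{rate} lies above every subsolution in $\Omega$. In particular, a large solution satisfying \eqref{rate} is the maximal solution.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:norm} and Theorem~\ref{thm:special}, we may assume that $f$ is normalized and $1<\omega<\infty$. We must show that the maximal solution $u$ satisfies $u\le v$. In Steps 1 and 2, constants depend only on $n$, $f$, and $v$ unless indicated.

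\smallskip
\emph{Step 1. Good levels.}
Since $\omega<\infty$, we have $\psi(t)\le C\psi(2t)$ for large $t$. Together with \eqref{rate}, \eqref{elem}, and $f(t)\ge F(t)/t$, this gives a constant $C_*\ge1$ and the bounds
\begin{equation}\label{doubling}
\psi(v)\le C_*d\quad\text{near }\partial\Omega,\qquad f(t)\ge\frac t{C\psi(t)^2}\quad\text{for large }t.
\end{equation}
Since $\omega>1$, there are $t_k\to\infty$ with $\psi(2t_k)\le C(\psi(2t_k)-\psi(4t_k))$. Put $r_k:=\psi(t_k)$. By \eqref{elem}, $F(2t_k)\le Ct_k^2/r_k^2$. Since $t_kf(t_k)\le F(2t_k)$, we get
\begin{equation}\label{good}
F(t_k)\le Ct_k^2/r_k^2,\qquad f(t_k)\le Ct_k/r_k^2 .
\end{equation}
If $\sigma_0\le t_k$ and $f(\sigma_0)>0$, two integrations by parts now yield
\begin{equation}\label{parts}
\int_{\sigma_0}^{t_k}\psi^2f'\,d\sigma\le r_k^2f(t_k)+2r_k\sqrt{2F(t_k)}+2t_k\le Ct_k.
\end{equation}

Let $a_k:=\frac12e^{-2C_H-1}t_k$. Suppose that $d(x)\ge r_k/C_*$ and $u(x)\le2a_k$. By \eqref{good}, we can choose $\rho=c\,r_k$ with a small fixed $c>0$ so that $2\rho<d(x)$ and $\rho\sqrt{F(t_k)}\le2a_k$. Then
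\[
\int_{2a_k}^{t_k}\frac{dt}{t+\rho\sqrt{F(t)}}\ge\frac12\log\frac{t_k}{2a_k}>C_H .
\]
Theorem~\ref{thm:julin} gives $0\le u\le t_k$ in $B_\rho(x)$. The interior gradient estimate then gives $|\nabla u(x)|\le C(t_k/\rho+\rho f(t_k))\le Ct_k/r_k$. By \eqref{doubling}, $f(a_k)\ge t_k/(Cr_k^2)$. Therefore, for large $k$,
\begin{equation}\label{layer}
\begin{gathered}
f(2a_k)\le Cf(a_k),\\
|\nabla u|^2\le Ca_kf(a_k)\quad\text{on }\{u\le2a_k,\ d\ge r_k/C_*\}.
\end{gathered}
\end{equation}

\smallskip
\emph{Step 2. Perturbing $u$ near a good level.}
We claim that for each $\mu\in(0,1)$ there is $\zeta=\zeta(\mu)>0$, independent of $k$, with the following property. There are $b_k\in(a_k,2a_k)$ and a smooth increasing function $\Phi_k$, equal to the identity outside $(a_k,2a_k)$, such that
\begin{equation}\label{bump}
\Phi_k(b_k)=b_k+\zeta a_k,\qquad\Delta\Phi_k(u)\ge\mu f(\Phi_k(u))\quad\text{in }\{d>r_k/C_*\}.
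\end{equation}
Choose an integer $m$ such that $\mu^{-m/2}$ is at least the constant in \eqref{layer}, and divide $[a_k,2a_k]$ into $m$ equal intervals. On one of them, say $I$, we have $\max_If\le\mu^{-1/2}\min_If$. Let $b_k$ be its midpoint. Fix $\chi\in C_c^\infty(-\frac12,\frac12)$ with $\chi\ge0$ and $\chi(0)=1$, and put
\[
\Phi_k(t)=t+\zeta a_k\,\chi\bigl(m(t-b_k)/a_k\bigr).
\]
For small $\zeta$ this function is increasing and maps $I$ onto itself. At points of $\{d>r_k/C_*\}$ where $u\in I$, \eqref{layer} gives
\[
\Delta\Phi_k(u)\ge(1-C\zeta m^2)f(u)\ge\sqrt\mu\,f(u)\ge\mu f(\Phi_k(u)),
\]
provided $\zeta$ is small. At the other points the inequality is clear.

\smallskip
\emph{Step 3. A ceiling with holes at all relevant scales.}
We shall need $T[w]\le Ct_k$ where $w\le t_k$. For this we choose a ceiling that keeps the superlevel sets thin.

Fix $x_0\in\Omega$ and a small $\ep\in(0,1)$, and let $N=1/\ep$. Choose $\bar r<d(x_0)$ so small that
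\[
(N+\sqrt n)\,\bar r<R/4,\qquad\phi(C_*\bar r)\ge1,\qquad\psi(v)\le C_*d\ \text{ on }\{d\le\bar r\}.
\]
Choose $\sigma_0\ge1$ so that $24n\,\psi(\sigma/(4n))\le\min\{\bar r,C\psi(\sigma)\}$ for $\sigma\ge\sigma_0$. After passing to a subsequence, we may assume that \eqref{layer} holds for all $k\ge1$ and that
\[
t_1\ge\sigma_0,\qquad r_1\le\bar r,\qquad u(x_0)\le a_1,\qquad t_k\le a_{k+1}.
\]
Let $\bar k$ be a positive integer, to be fixed in Step 5. Set $r':=r_{\bar k}/(4C_*)$, and choose
\[
M\ge\max\Bigl\{\phi(r'),\ 2\max_{\{d\ge r'\}}u\Bigr\}.
\]
Note that $M\ge t_{\bar k}$.

Consider the finitely many pairs $(z,r)$ where $r\in[r_{\bar k},\bar r]$ is a power of $2$ and $z\in r\mathbb Z^n\cap B_{4R}$. If $\overline B_{Nr}(z)$ contains a point $y\in\Omega$ with $d(y)\ge r$, select one cube $\cC(y,r)$ with such a center, and call it \emph{interior}. Otherwise select $\cC(z,r)$, and call the ball $\overline B_{Nr}(z)$ \emph{blocked}. Let $E$ be the union of the blocked balls, and put
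\[
O:=\{x\in\Omega:d(x)>r'\}\setminus E.
\]
This set is open and contains $x_0$, and $\partial O\subset E\cup\{d=r'\}$. Let $W\in\cS_{1/2}$ be the minimum of $M$, $W_0$, and the barriers $U_{y,r}$ of all selected cubes. It has three properties.
\begin{enumerate}
\item[(a)] If $w\in\cS_1$, $w\le W$, and $k\le\bar k$, then $T[w]\le C_3t_k$ on $\overline B_{3R}\cap\{w\le t_k\}$. Here $C_3$ depends on $N$ and $\sigma_0$, but not on $k$, $\bar k$, or $M$.
\item[(b)] $W\ge\max\{2u,\phi(d)\}$ on $\overline O$.
\item[(c)] $W=M$ on $\overline B_{r'}(x)$ whenever $x\in\overline O$ and $d(x)=r'$.
\end{enumerate}

To prove (a), let $\sigma_0\le\sigma\le t_{\bar k}$, and let $r$ be the power of $2$ with
\[
12n\,\psi(\sigma/(4n))\le r<24n\,\psi(\sigma/(4n)).
\]
Then $r_{\bar k}\le r\le\min\{\bar r,C\psi(\sigma)\}$. By \eqref{cube}, $W\le\sigma$ on $\cC(y,r/2)$ for every selected cube $\cC(y,r)$ of this size. Every point of $B_{3R}$ is within distance $(N+\sqrt n)r$ of such a center $y$. Lemma~\ref{lem:holes} gives $\tau[w>\sigma]\le C(N)\psi(\sigma)^2$. The levels $\sigma\le\sigma_0$ contribute at most $3R^2f(\sigma_0)$ to $T[w]$, so (a) follows from \eqref{parts}.

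For (b), note that $\overline O$ misses the interior of every blocked ball, so it meets only interior cubes. An interior cube $\cC(y,r)$ lies in $\{d>r/2\}$. Thus (b) follows from \eqref{cube} and the choice of $M$.

For (c), observe that $r'\le r/4$ for every selected size $r$. The ball $\overline B_{r'}(x)$ lies in $\{d\le r/2\}$, so it misses the interior cubes. It misses any other selected cube $\cC(z,r)$ because $|x-z|\ge Nr\ge r$.

\smallskip
\emph{Step 4. Two deformations.}
A blocked ball $\overline B_{Nr}(z)$ that meets $\Omega$ is contained in $B_R$, and $v^M\ge\phi(C_*r)$ on it. Moreover,
\[
\int_{\phi(C_*r)}^M\frac{dt}{Nr\sqrt{F(t)}}\le\sqrt2\,C_*\ep .
\]
Deform $v^M$ with ceiling $\min\{W_0,M\}$ and duration $\sqrt2\,C_2C_*\ep$. By Lemma~\ref{lem:cost}, the final function $\hat v\in\cS_1$ satisfies
\begin{equation}\label{vhat}
\hat v\ge v^M,\qquad\hat v=M\ \text{ on }E\cap\Omega,\qquad\hat v(x_0)\le v(x_0)+C\ep .
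\end{equation}
Here $C$ depends on $v(x_0)$, but not on $\ep$, $\bar k$, or $M$.

Now let $(w_j)$ be a deformation of $w_0:=\min\{\hat v,W\}$ with ceiling $W$ and duration $\Theta:=3C_2C_*$. Neither $\Theta$ nor the corresponding $\kappa$ depends on $\ep$ or $\bar k$. By (b), \eqref{doubling}, and \eqref{vhat}, for all $j$ and all $k\le\bar k$,
\begin{equation}\label{side}
w_j\ge2u\ \text{ on }\overline O\cap E,\qquad w_j\ge t_k\ \text{ on }\overline O\cap\{d\le r_k/C_*\}.
\end{equation}
If $x\in\overline O$ and $d(x)=r'$, then $w_0\ge\phi(2C_*r')$ on $\overline B_{r'}(x)$ by (c). Since
\[
\int_{\phi(2C_*r')}^M\frac{dt}{r'\sqrt{F(t)}}\le2\sqrt2\,C_*,
\]
Lemma~\ref{lem:cost}(ii) gives $w_J(x)=M$. Thus $w_J\ge u$ on $\partial O$, and hence
\begin{equation}\label{start}
w_J\ge u\qquad\text{on }\overline O.
\end{equation}

\smallskip
\emph{Step 5. Shortening the deformation.}
Let $\mu:=1-\kappa\ep$ and $\zeta:=\zeta(\mu)$, and set
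\[
\delta:=\frac{\zeta a_k}{2C_1C_3t_k}.
\]
This number does not depend on $k$, $\bar k$, or $M$. We may therefore fix $\bar k\ge2\Theta/\delta$. We then take $J$ so large that $h\le\delta/2$.

\smallskip
\noindent\emph{Claim.} Suppose that $1\le k\le\bar k$, $jh\ge\ep$, and $w_j\ge u$ on $\overline O\cap\{u\le t_k\}$. Then $w_i\ge u$ on $\overline O\cap\{u\le a_k\}$ whenever $0\le i\le j$ and $(j-i)h\le\delta$.
\smallskip

To prove this, put
\[
O_t:=O\cap\{d>r_k/C_*\}\cap\{u<t\}.
\]
A boundary point of $O_t$ lies in $E$, or satisfies $d=r_k/C_*$, or satisfies $u=t$. On $\overline{O_{t_k}}$ we have $\Phi_k(u)\le\min\{2u,t_k\}$. By \eqref{side} and the hypothesis, $w_j\ge\Phi_k(u)$ on $\partial O_{t_k}$. Since $jh\ge\ep$, we have $w_j\in\cS_\mu$. So \eqref{bump} and comparison for the nonlinearity $\mu f$ give $w_j\ge\Phi_k(u)$ on $\overline{O_{t_k}}$.

Let $x\in\partial O_{b_k}$ with $u(x)=b_k$. We have just shown that $w_j(x)\ge b_k+\zeta a_k$. Suppose that $w_i(x)<b_k$. Then \eqref{speed} and (a) give, by induction on $l=i,\dots,j$,
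\[
w_l(x)\le b_k+(l-i)\,h\,C_1C_3t_k\le b_k+\tfrac12\zeta a_k\le t_k .
\]
For $l=j$ this is a contradiction. Thus $w_i(x)\ge u(x)$. Together with \eqref{side}, this gives $w_i\ge u$ on $\partial O_{b_k}$, and hence in $O_{b_k}$. Any remaining point of $\overline O\cap\{u\le a_k\}$ is covered by \eqref{side}. The claim is proved.

By \eqref{start}, we can apply the claim with $j=J$ and $k=\bar k$. Since $t_{k-1}\le a_k$, we can then repeat it with $k=\bar k-1,\bar k-2,\dots$, as long as $jh\ge\ep$. Each application lowers $jh$ by at least $\delta/2$, or lowers it to $0$. After at most $\bar k$ applications we reach an index $j$ with $jh<\ep$ and $w_j\ge u$ on $\overline O\cap\{u\le a_1\}$. This set contains $x_0$. By Lemma~\ref{lem:cost}(i) and \eqref{vhat},
\[
u(x_0)\le w_j(x_0)\le v(x_0)+C\ep ,
\]
with $C$ independent of $\ep$. Letting $\ep\to0$ completes the proof.
\end{proof}

\begin{corollary}
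Let $f$ and $\Omega$ be as in Theorem~\ref{thm:crit}. A large solution $u$ for which $Q_u$ is bounded near $\partial\Omega$ is the maximal solution.
\end{corollary}

\begin{proof}
We have $|\nabla\psi(u)|^2=Q_u$, and $\psi(u)\to0$ at $\partial\Omega$. Integrating along the segment to a nearest boundary point gives $\psi(u)\le Cd$, which implies \eqref{rate}.
\end{proof}

\section{Uniqueness under the capacity density condition}\label{sec6}

It remains to verify \eqref{rate}.

\begin{lemma}\label{lem:cdc}
If $\Omega$ satisfies \eqref{CDC}, then every large supersolution $v$ satisfies \eqref{rate}.
\end{lemma}

\begin{proof}
For $r\ge0$ let $K_r:=\R^n\setminus\{x\in\Omega:d(x)>r\}$. Let $y\in\partial K_r$, and choose $z\in\partial\Omega$ with $|y-z|=r$. Let $0<\rho\le r_0$. If $\rho\le2r$, the set $K_r\cap\overline B_\rho(y)$ contains a ball of radius $\rho/2$. If $\rho>2r$, it contains $\overline B_{\rho/2}(z)\setminus\Omega$. In both cases its capacity relative to $B_{2\rho}(y)$ is at least $c\rho^{n-2}$, with $c>0$ independent of $r$.

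The standard boundary decay estimate (see \cite{An} or \cite[Chapter~6]{HKM}) therefore provides $C,\alpha>0$, independent of $r$, with the following property. If $w\ge0$ is continuous and subharmonic in $B_\rho(y)$, with $\rho\le r_0$, and vanishes on $K_r$, then
\begin{equation}\label{decay}
w(x)\le C\bigl(|x-y|/\rho\bigr)^\alpha\sup_{B_\rho(y)}w .
\end{equation}

Fix $\beta>1$ and let $\theta=1-1/\beta$. Suppose that $v\ge s$ on $K_r$, and put $\rho^2=n\theta s/f(s)$. By \eqref{elem}, $f(s)/s\ge F(s)/s^2\to\infty$, so $\rho\le r_0$ for large $s$. For $y\in\partial K_r$, the function
\[
w(x):=\Bigl((s-v(x))_+-\frac{f(s)}{2n}\bigl(\rho^2-|x-y|^2\bigr)\Bigr)_+
\]
is subharmonic in $B_\rho(y)$, vanishes on $K_r$, and is at most $s$. By \eqref{decay},
\[
s-v(x)\le\tfrac12\theta s+Cs\bigl(|x-y|/\rho\bigr)^\alpha .
\]
Hence there is $c_\beta>0$ such that, for all large $s$ and all $r\ge0$,
\begin{equation}\label{advance}
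v\ge s\ \text{ on }K_r\quad\Longrightarrow\quad v\ge s/\beta\ \text{ on }K_{r+c_\beta\sqrt{s/f(s)}}\,.
\end{equation}

Let $t$ be large and $s_j=\beta^jt$. Since $v=\infty$ on $K_0$, we can iterate \eqref{advance} downwards from any level $s_j$. We find that $v(x)\ge t$ whenever
\[
d(x)<c_\beta\sum_{j\ge1}\sqrt{s_j/f(s_j)} .
\]
Since $F(s_{j+1})\ge(\beta-1)s_jf(s_j)$, \eqref{elem} gives
\[
\psi(s_{j+1})-\psi(s_{j+2})\le C_\beta\sqrt{s_j/f(s_j)} .
\]
Thus $v(x)\ge t$ whenever $d(x)<c_\beta'\,\psi(\beta^2t)$. For $x$ near $\partial\Omega$, the choice $t=\beta v(x)$ forces $d(x)\ge c_\beta'\,\psi(\beta^3v(x))$. Since $\beta>1$ is arbitrary, this is \eqref{rate}.
\end{proof}

\begin{theorem}\label{thm:cdc}
Let $f:\R\to\R$ be any continuous nondecreasing function satisfying \eqref{KO}. Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain satisfying \eqref{CDC}. Then \eqref{BVP} has exactly one solution. Moreover, every subsolution in $\Omega$ lies below every large supersolution.
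\end{theorem}

\begin{proof}
The last assertion follows from Lemma~\ref{lem:norm}, Lemma~\ref{lem:cdc}, and Theorem~\ref{thm:crit}. It implies uniqueness.

Existence is classical. By \eqref{CDC} and the Wiener criterion, $\tau[\Omega]$ vanishes continuously on $\partial\Omega$. For large $m$, the functions $m-f(m)\tau[\Omega]$ and $m$ are an ordered subsolution and supersolution. So there is a solution $u_m\in C(\overline\Omega)$ equal to $m$ on $\partial\Omega$. These solutions increase with $m$ and are locally bounded by the Keller--Osserman estimate. Their limit solves \eqref{BVP}.
\end{proof}

For slowly growing nonlinearities, such as $f(t)=t(\log t)^p$ with $p>2$, the criterion applies without any quantitative assumption on the boundary.

\begin{corollary}\label{cor:slow}
Let $f$ be continuous and nondecreasing, with \eqref{KO} and $\psi(2t)/\psi(t)\to1$ as $t\to\infty$. If $\Omega$ is a bounded domain with $\partial\Omega=\partial\overline\Omega$, then \eqref{BVP} has at most one solution.
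\end{corollary}

\begin{proof}
By Lemma~\ref{lem:norm} and Theorem~\ref{thm:crit}, it suffices to verify \eqref{rate} for a large supersolution $v$ when $f$ is normalized. Let $z\notin\overline\Omega$. The statement
\begin{equation}\label{ballprop}
v\ge s\qquad\text{on }\overline B_{\psi(s)/2}(z)
\end{equation}
holds for all sufficiently large $s$, since the ball then misses $\Omega$.

Suppose that it holds for $s$, and let $\psi(\sigma)=2\psi(s)$ and $\rho=\psi(s)/2$. For $\sigma\le t\le s$ we have $t/\rho\le4\sqrt{F(t)}/\gamma(t)$. By \eqref{gamma}, there is $\sigma_1$, independent of $z$, such that for $\sigma\ge\sigma_1$ the denominator in Lemma~\ref{lem:spread} with $\lambda=1$ is at most $2\sqrt{2F(t)}$ on $[\sigma,s]$. That lemma, applied to $\min\{v,s\}$, then gives \eqref{ballprop} for $\sigma$.

By induction, \eqref{ballprop} holds for all $s\ge\sigma_1$. Every boundary point is a limit of points $z\notin\overline\Omega$. Hence $\psi(v)\le2d$ near $\partial\Omega$, and \eqref{rate} follows.
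\end{proof}

\begin{thebibliography}{99}

\bibitem{ACF} H. W. Alt, L. A. Caffarelli, and A. Friedman, \emph{Variational problems with two phases and their free boundaries}, Trans. Amer. Math. Soc. \textbf{282} (1984), 431--461.

\bibitem{An} A. Ancona, \emph{On strong barriers and an inequality of Hardy for domains in $\R^n$}, J. London Math. Soc. (2) \textbf{34} (1986), 274--290.

\bibitem{BM} C. Bandle and M. Marcus, \emph{``Large'' solutions of semilinear elliptic equations: existence, uniqueness and asymptotic behaviour}, J. Anal. Math. \textbf{58} (1992), 9--24.

\bibitem{CD} O. Costin and L. Dupaigne, \emph{Boundary blow-up solutions in the unit ball: asymptotics, uniqueness and symmetry}, J. Differential Equations \textbf{249} (2010), 931--964.

\bibitem{CDG} O. Costin, L. Dupaigne, and O. Goubet, \emph{Uniqueness of large solutions}, J. Math. Anal. Appl. \textbf{395} (2012), 806--812.

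\bibitem{DKS} H. Dong, S. Kim, and M. Safonov, \emph{On uniqueness of boundary blow-up solutions of a class of nonlinear elliptic equations}, Comm. Partial Differential Equations \textbf{33} (2008), 177--188.

\bibitem{ES} L. C. Evans and J. Spruck, \emph{Motion of level sets by mean curvature. I}, J. Differential Geom. \textbf{33} (1991), 635--681.

\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen, and O. Martio, \emph{Nonlinear potential theory of degenerate elliptic equations}, Oxford University Press, 1993.

\bibitem{J} V. Julin, \emph{Generalized Harnack inequality for semilinear elliptic equations}, J. Math. Pures Appl. \textbf{106} (2016), 877--904.

\bibitem{K} J. B. Keller, \emph{On solutions of $\Delta u=f(u)$}, Comm. Pure Appl. Math. \textbf{10} (1957), 503--510.

\bibitem{Kim} S. Kim, \emph{Boundary blow-up solutions: gradient asymptotics and uniqueness}, arXiv:2608.17186 (2026).

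\bibitem{LM} A. C. Lazer and P. J. McKenna, \emph{Asymptotic behavior of solutions of boundary blowup problems}, Differential Integral Equations \textbf{7} (1994), 1001--1019.

\bibitem{LY} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. \textbf{156} (1986), 153--201.

\bibitem{LN} C. Loewner and L. Nirenberg, \emph{Partial differential equations invariant under conformal or projective transformations}, in Contributions to Analysis, Academic Press, 1974, 245--272.

\bibitem{LGMV} J. L\'opez-G\'omez, L. Maire, and L. V\'eron, \emph{General uniqueness results for large solutions}, Z. Angew. Math. Phys. \textbf{71} (2020); arXiv:1912.10861.

\bibitem{MV1} M. Marcus and L. V\'eron, \emph{Uniqueness and asymptotic behavior of solutions with boundary blow-up for a class of nonlinear elliptic equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{14} (1997), 237--274.

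\bibitem{MV2} M. Marcus and L. V\'eron, \emph{Existence and uniqueness results for large solutions of general nonlinear elliptic equations}, J. Evol. Equ. \textbf{3} (2003), 637--652.

\bibitem{MV3} M. Marcus and L. V\'eron, \emph{Maximal solutions for $-\Delta u+u^q=0$ in open or finely open sets}, J. Math. Pures Appl. \textbf{91} (2009), 256--295.

\bibitem{O} R. Osserman, \emph{On the inequality $\Delta u\ge f(u)$}, Pacific J. Math. \textbf{7} (1957), 1641--1647.

\bibitem{W} H. F. Weinberger, \emph{Remark on the preceding paper of Serrin}, Arch. Rational Mech. Anal. \textbf{43} (1971), 319--320.

\end{thebibliography}

\end{document}
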